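\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{\bf\Large Characterizing the thin-film equation with thermal noise:\\
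Uniqueness, universality and rupture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global solutions of the one-dimensional thin-film equation with mobility $h^m$, $m>0$, driven by conservative space-time white noise, for initial laws with bounded density with respect to the Gibbs measure. Their law is characterized by two a priori bounds and a weak formulation that contains neither a counterterm nor a reflection term. They are the scaling limit of a class of reversible lattice models with general, possibly non-convex, interaction.

Furthermore, we prove that the film touches the substrate if and only if $m<7$. More precisely, the set of times at which it has at least $k$ zeros has Hausdorff dimension $1-k/(8-m)$ if $k<8-m$, and is empty otherwise.
\end{abstract}

\noindent{\small\textbf{MSC 2020:} 60H17, 60J46, 60K35, 76A20.}

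\tableofcontents

\section{Introduction}

The subject of this work is the thin-film equation with thermal noise,
\begin{equation}\label{spde}
\partial_t h+\partial_x\big(h^m\partial_x^3h\big)=\partial_x\big(\sqrt{2h^m}\,\xi\big).
\end{equation}
Here $h\geq0$ is the height of a liquid film over the circle $\T=\R/\mathbb Z$, and $\xi$ is space-time white noise. The mobility exponent $m>0$ is arbitrary; the no-slip condition at the substrate gives $m=3$. The equation was proposed in \cite{DMS05,GMR06}, and the form of its noise is dictated by the fluctuation-dissipation relation. It is quasilinear and has no comparison principle. It degenerates where $h$ vanishes, and it is singular because $h$ is as rough as a Brownian path.

For noise that is smooth in space there is a substantial existence theory, see \cite{FG18,GG20,DGGG21,AS24}. It rests on energy and entropy estimates that are lost for white noise.

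White noise is the target of the approach to quasilinear equations developed in \cite{OW19,OSSW21,LOTT21} within the theory of regularity structures \cite{Hai14}. In \cite{Tem23}, Tempelmayr gave a characterization of the renormalized model that makes sense without mollification, and deduced that the model is universal. He named the thin-film equation as a further example. He also proposed lattice approximations, weak universality, and qualitative properties that approximations do not possess as applications of such a characterization. In \cite{GT23}, the model for the thin-film equation was constructed and estimated. These results concern the model and not the solution, and they describe the equation only where the mobility is non-degenerate.

In \cite{GGKO23}, a discretization of \eqref{spde} was introduced that is reversible for a discrete Gibbs measure and stays strictly positive if $m\geq3$. A formal large deviation analysis there suggests that the continuum film nevertheless touches down, and singles out the exponent $m=8$.

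To our knowledge, the existence of a solution of \eqref{spde}, the convergence of its discretizations, and the question of touch-down were open for every $m>0$. We answer all three for initial data distributed absolutely continuously with respect to the Gibbs measure.

\subsection*{Main results}

\begin{itemize}
\item {\bf Characterization.} Definition~\ref{def} says what a solution of \eqref{spde} is. By Theorem~\ref{thm}, a solution exists for all times, also beyond touch-down, and is unique in law.
\item {\bf Convergence.} The discretization of \cite{GGKO23} converges to this solution. This is a special case of Theorem~\ref{thm2}.
\item {\bf Universality.} By the same theorem, the limit does not depend on how the mobility is discretized, and it depends on the microscopic interaction only through a variance. The interaction need not be convex or close to quadratic.
\item {\bf Rupture.} The film touches down if and only if $m<7$. Theorem~\ref{thm3} determines the maximal number of simultaneous zeros and the dimension of the corresponding sets of times. For $m=3$ the times of touch-down form a set of dimension $4/5$, and four simultaneous zeros occur but five do not.
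\end{itemize}
For comparison, without noise positive solutions stay positive if $m\geq7/2$, see \cite{BF90,BBD95}.

We use no result from regularity structures. What we take from \cite{Tem23} is the principle that derivatives in smooth directions do not see the divergences, and can therefore characterize a rough object. We apply it to functions of the state under the Gibbs measure, which leads to Dirichlet forms.

The closest earlier work concerns constant mobility. There the equation needs a reflection term; it was solved in \cite{DZ07} and derived from lattice models with convex interaction in \cite{Zam08}, see also \cite{ASZ09}. These works rely on convexity in a fixed Hilbert space, which a state-dependent mobility destroys. A different quasilinear singular equation was solved by Dirichlet forms in \cite{DS22}. Our notion of solution and the scheme of the uniqueness proof are adapted from the theory of energy solutions of semilinear equations \cite{GJ14,GP20,GPP24}. The convergence proof is an instance of Mosco convergence with varying measures \cite{KS03}. For second-order equations with reflection, the number of simultaneous zeros was bounded in \cite{DMZ06} by means of the comparison principle.

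\begin{notation}
We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the scalar product and norm of $L^2(\T)$. We fix an even smooth probability density $\rho$ supported in $(-1,1)$ and set
\[
\rho_j=2^j\rho(2^j\cdot),\quad P_jh=\rho_j*h,\quad \Delta_j=P_j-P_{j-1}\quad\text{for }j\geq1,\qquad P_0h=\textstyle\int_\T h .
\]
We also fix a smooth non-decreasing function $\theta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. The functions $\varphi,\psi,\phi$ on $\T$ are always smooth. The constant in $\lesssim$ may depend on the parameters of the equation, on test functions and on a time horizon, but never on a mollification scale or a mesh size.
\end{notation}

\subsection{The Gibbs measure and its Dirichlet form}\label{sec:form}

Fix a mean height $\bar h>0$. Other temperatures and other lengths of the circle reduce to this setting by scaling. Let
\[
E=\{h\in C(\T)\,|\,\textstyle\int_\T h=\bar h\},\qquad E_+=\{h\in E\,|\,\min h>0\}.
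\]
Let $\mu$ be the law of $\bar h+B-\int_\T B$, where $B$ is a standard Brownian bridge. The Gibbs measure of \eqref{spde} is
\[
\nu=\mu(\,\cdot\,|\,E_+).
\]

We use standard facts on Gaussian measures \cite{Bog98}. The measure $\mu$ has full support in $E$, and H\"older norms of exponent below $1/2$ have Gaussian tails. For $\phi$ of mean zero,
\begin{equation}\label{cm}
\int G(h+\phi)\,d\mu=\int G(h)\exp\big(-(h,\phi'')-\tfrac12\|\phi'\|_2^2\big)\,d\mu .
\end{equation}
If $\phi\neq0$ we can write $h=y+s\phi$ with $(y,\phi'')=0$. Then $y$ and $s$ are independent, and $s$ has a Gaussian density $\mathsf g$ with
\begin{equation}\label{line}
\mathsf g'(s)=(h,\phi'')\,\mathsf g(s).
\end{equation}
``Almost every line in direction $\phi$'' refers to the law of $y$.

Let $\cC$ be the algebra of cylindrical functions
\begin{equation}\label{cyl}
F(h)=f\big((h,\varphi_1),\dots,(h,\varphi_n)\big),\qquad f\in C_b^\infty(\R^n).
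\end{equation}
A linear function $(h,\varphi)$ is bounded on $E_+$ and is regarded there as an element of $\cC$. We set $\nabla F=\sum_i\partial_if\,\varphi_i'$, so that the derivative of $F$ in direction $\psi'$ is
\begin{equation}\label{grad}
\partial_{\psi'}F=-(\nabla F,\psi).
\end{equation}

We say that $u\in L^2(\nu)$ belongs to $\W$ if there is a measurable $\nabla u:E_+\times\T\to\R$ with the following properties. First, $(\nabla u,1)=0$ and
\[
\cE(u):=\int\Gamma(u)\,d\nu<\infty,\qquad\text{where}\quad\Gamma(u):=\int_\T h^m(\nabla u)^2\,dx .
\]
Second, for every non-constant $\psi$, the identity \eqref{grad} holds for $u$ in the sense of distributions on the intersection of $E_+$ with almost every line in direction $\psi'$.

We equip $\W$ with the norm $\|u\|_1^2=\int u^2d\nu+\cE(u)$. Let $\H$ be the closure of $\cC$ in $\W$, and let $\|\cdot\|_{-1}$ be the norm of the dual space $\H^*$. Thus
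\[
\|G\|_{-1}=\sup\Big\{\int GF\,d\nu\ \Big|\ F\in\cC,\ \|F\|_1\leq1\Big\}\qquad\text{for }G\in L^2(\nu).
\]
Define the bounded operator $L:\H\to\H^*$ by $\langle LF,U\rangle=-\cE(F,U)$. By Lemma~\ref{lem:basic} below, its restriction to $D(L)=\{F\in\H\,|\,LF\in L^2(\nu)\}$ is self-adjoint and generates a Markov semigroup $T_t$ on $L^2(\nu)$.

\subsection{What to expect}

The discussion in this subsection is heuristic and is not used in the proofs.

Under $\mu$, the random variables $P_jh(x)$ and $\partial_x^3P_jh(x)$ are independent. The product of the second with a function of the first is therefore already a Wick product, and one expects that no counterterm is needed. In the deterministic theory \cite{BF90}, the flux $h^m\partial_x^3h$ is only integrated over the set $\{h>0\}$. Accordingly, we fix $\gamma\in(0,1/2)$ and approximate the flux by
\begin{equation}\label{flux}
J_j(h):=\theta(2^{\gamma j}P_jh)\,(P_jh)^m\,\partial_x^3P_jh .
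\end{equation}

We turn to touch-down. A dip of the film to height $\eps$ has width $\eps^2$. The equation is of fourth order and the mobility in the dip is $\eps^m$, so the dip lives for a time $\eps^{8-m}$. Under $\nu$, the probability of $k$ separate dips is of order $\eps^k$. Such configurations should thus be visited $\eps^{k+m-8}$ times per unit time. The exponent $m=8$ is where the lifetime ceases to be small. The factor $\eps^k$, which is invisible at the level of large deviations, moves the threshold for $k=1$ to $m=7$.

\subsection{Assumption and main results}

\begin{definition}\label{def}
Let $W$ be a cylindrical Wiener process on $L^2(\T)$ over a filtered probability space. An adapted process $(h_t)_{t\geq0}$ with continuous paths in $\overline{E_+}\subset C(\T)$ is a \emph{solution} of \eqref{spde} if the following holds.
\begin{itemize}
\item For all $\varphi$ and $t$, with the limit taken in probability,
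\begin{equation}\label{weak}
(h_t-h_0,\varphi)=\lim_{j\to\infty}\int_0^t\big(J_j(h_s),\varphi'\big)\,ds-\int_0^t\big(\sqrt{2h_s^m}\,\varphi',dW_s\big).
\end{equation}
\item For every $T$ there is $C$ such that for $0\leq s\leq t\leq T$ the law of $h_t$ is bounded by $C\nu$, and
\begin{equation}\label{energy}
\E\Big|\int_s^tG(h_r)\,dr\Big|^2\leq C(t-s)\|G\|_{-1}^2\qquad\text{for all }G\in L^2(\nu).
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}[Existence and uniqueness]\label{thm}
Let $m>0$. For every probability density $p\in L^\infty(\nu)$ there is a solution of \eqref{spde} with initial law $p\nu$, and it is unique in law. It is the Markov process with semigroup $T_t$; in particular its law does not depend on $\rho$, $\theta$ or $\gamma$.

The solution is locally H\"older continuous with any exponent below $1/2$ in space and below $1/8$ in time. The law of $h_t$ converges to $\nu$ in total variation as $t\to\infty$. If $m>2$, all of this remains true when the factor $\theta$ is omitted from \eqref{flux}.
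\end{theorem}

Uniqueness is proved in Section~\ref{sec:unique} and the other assertions in Section~\ref{sec:exist}. We write $\P_\nu$ for the law of the stationary solution, and $\P_{p\nu}=p(h_0)\P_\nu$ for any probability density $p$, bounded or not.

We now introduce the lattice models. They are specified by an interaction $V$ and a mobility $\mathsf m$.

\begin{assumption}\label{ass}\leavevmode
\begin{itemize}
\item[i)] $V\in C^1(\R)$, and $e^{-V}$ is a probability density with mean $0$, variance $1$ and finite moments of all orders. Moreover $\int (V')^2e^{-V}<\infty$.
\item[ii)] $\mathsf m:[0,\infty)^2\to[0,\infty)$ is continuous, grows at most polynomially, is positive on $(0,\infty)^2$, and satisfies $\mathsf m(r,r)=r^m$.
\end{itemize}
\end{assumption}

Let $x_i=i/N$. Let $K_N$ be the simplex of all $h\in\overline{E_+}$ that are affine on each $[x_i,x_{i+1}]$, and write $\partial_i$ for the derivative with respect to $h(x_i)$. We define the probability measure $\nu_N$ on $K_N$ and the form $\cE_N$ by
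\begin{gather*}
d\nu_N\propto\exp\Big(-\sum_iV(\eta_i)\Big)dh,\qquad \eta_i=\sqrt N\big(h(x_{i+1})-h(x_i)\big),\\
\cE_N(F)=\int\frac1N\sum_i\mathsf m\big(h(x_i),h(x_{i+1})\big)(\nabla_iF)^2\,d\nu_N,\qquad\nabla_i=N^2(\partial_{i+1}-\partial_i).
\end{gather*}
This form is closable on $C^\infty(K_N)$, because its coefficients are continuous and positive in the interior. Let $h^N$ be the diffusion associated with the closure, see Section~\ref{sec:exist}. In this diffusion neighbouring sites exchange mass, and the boundary of $K_N$ is reflecting if it is reached. The scheme of \cite{GGKO23} corresponds to
\[
V(\eta)=\tfrac12\eta^2+{\rm const},\qquad \mathsf m(a,b)=(b-a)\Big/\int_a^br^{-m}\,dr .
\]

\begin{theorem}[Convergence]\label{thm2}
Let $m>0$ and let Assumption~\ref{ass} hold. Suppose that the initial laws $p_N\nu_N$ of $h^N$ converge weakly on $E$, and that $\sup_N\int p_N\log p_N\,d\nu_N<\infty$. Then their limit has the form $p\nu$, and $h^N$ converges in law to $\P_{p\nu}$ in $C([0,T]\times\T)$ for every $T$.
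\end{theorem}

\begin{theorem}[Rupture]\label{thm3}
Let $m>0$, let $k\geq1$ be an integer, and set
\[
\cT_k=\{t\geq0\,|\,h_t\text{ has at least }k\text{ zeros}\}.
\]
For every probability density $p$, the following holds $\P_{p\nu}$-almost surely.
\begin{itemize}
\item[\rm i)] If $k\geq8-m$, then $\cT_k$ is empty.
\item[\rm ii)] If $k<8-m$, then $\cT_k$ is unbounded and has Hausdorff dimension $1-\frac{k}{8-m}$.
\end{itemize}
\end{theorem}

These theorems are proved in Sections~\ref{sec:convergence} and~\ref{sec:rupture}. Together they show that for $3\leq m<7$ the positivity of the scheme of \cite{GGKO23} is lost in the continuum limit.

\begin{corollary}
In the setting of Theorem~\ref{thm2}, let $q_N(T,\delta)$ be the probability that $\min_{[0,T]\times\T}h^N<\delta$. Then
\begin{align*}
\lim_{T\to\infty}\lim_{\delta\to0}\liminf_{N\to\infty}q_N(T,\delta)&=1&&\text{if }m<7,\\
\lim_{\delta\to0}\limsup_{N\to\infty}q_N(T,\delta)&=0\quad\text{for all }T&&\text{if }m\geq7 .
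\end{align*}
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm2}, the portmanteau theorem, and Theorem~\ref{thm3} with $k=1$.
\end{proof}

\begin{remark}[Comparison to \cite{Tem23,GT23}]
In these works the noise is mollified. This breaks the fluctuation-dissipation relation and leads to a counterterm of the form $\partial_x(c(h)\partial_xh)$. In \eqref{weak} the noise is left untouched and the solution is mollified.

Our solutions are weak in the probabilistic sense. We do not prove that $h$ is a function of $h_0$ and $W$, or that it agrees with a pathwise solution built on the model of \cite{GT23}. Disintegrating $\P_\nu$ gives a process for $\nu$-almost every initial profile, but not for every one.
\end{remark}

We close this section with some elementary properties of $\cE$.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{itemize}
\item[\rm i)] $\W$ is a Hilbert space. The gradient obeys the product and chain rules, and $\nabla u=\nabla v$ almost everywhere on $\{u=v\}$. The pair $(\cE,\H)$ is a Dirichlet form.
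\item[\rm ii)] If countably many $F_i\in\cC$ take values in $[0,1]$ and $\sup_i\Gamma(F_i)\in L^1(\nu)$, then $F=\sup_iF_i$ belongs to $\H$ and $\cE(F)\leq\int\sup_i\Gamma(F_i)\,d\nu$.
\item[\rm iii)] If $\cE(u)=0$, then $u$ is constant. Hence $T_tG\to\int G\,d\nu$ in $L^2(\nu)$ as $t\to\infty$, for every $G\in L^2(\nu)$.
\end{itemize}
\end{lemma}

\begin{proof}
On a compact segment in $E_+$ the mobility is bounded below. A Cauchy sequence in $\W$ therefore has a subsequence that converges locally in $H^1$ on almost every line in a given direction. This gives completeness. The rules of calculus hold on lines, and countably many $\psi$ determine $\nabla u$. The Markov property follows from the chain rule on $\cC$. This proves i).

For ii) we argue as in \cite{RS92}. By i), finite maxima belong to $\H$ and satisfy $\Gamma(\max_iF_i)\leq\max_i\Gamma(F_i)$. They are bounded in $\H$ and converge to $F$ in $L^2(\nu)$, hence weakly in $\H$.

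For iii), suppose that $A=\{u>c\}$ and $A'=\{u\leq c\}$ both have positive measure. Since $E_+$ is convex, $u$ is constant on its intersection with almost every line. Hence $\mu((A+\phi)\cap A')=0$ for every $\phi$ of mean zero. Now let $\phi$ range over the rational combinations of the Fourier basis of the Cameron--Martin space. The union of the sets $A+\phi$ has full measure by the Gaussian zero-one law, which is a contradiction. The last assertion follows from the spectral theorem.
\end{proof}

\section{Uniqueness of the solution}\label{sec:unique}

The uniqueness part of Theorem~\ref{thm} is contained in the following statement.

\begin{proposition}[Uniqueness]\label{unique}
Every solution satisfies $\E[G(h_t)\,|\,\mathcal F_s]=T_{t-s}G(h_s)$ for all $s\leq t$ and all bounded $G$.
\end{proposition}

For $F$ as in \eqref{cyl}, a formal application of It\^o's formula to \eqref{weak} produces
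\[
L_jF:=\big(J_j(h),\nabla F\big)+\sum_{i,l}\partial_i\partial_lf\int_\T h^m\varphi_i'\varphi_l'\,dx .
\]
The next lemma is the reason why neither a counterterm nor a reflection term appears.

\begin{lemma}\label{lem:generator}
There is $c>0$ such that $\|L_jF-LF\|_{-1}\lesssim2^{-cj}$ for every $F\in\cC$.
\end{lemma}

\begin{proof}
Write $\eps=2^{-\gamma j}$ and $a(h,x)=\theta(P_jh(x)/\eps)(P_jh(x))^m$. Set
\[
\omega(h)=\sup_{|z-z'|\leq2^{1-j}}|h(z)-h(z')|,\qquad\Theta=1-\theta(4\omega/\eps).
\]
The function $\Theta$ is Lipschitz on $E$ with constant $\lesssim1/\eps$. It vanishes unless $\omega\leq\eps/2$, and it equals $1$ outside the event $\mathcal B=\{\omega\geq\eps/4\}$. Since $\gamma<1/2$, the probability $\nu(\mathcal B)$ decays faster than any power of $2^{-j}$.

If $\omega\leq\eps/2$ and $|z-x|\leq2^{-j}$, then $|h(z)-P_jh(x)|\leq\eps/2$. In this situation $a(h,x)\neq0$ implies $h(z)\geq\frac12P_jh(x)\geq\eps/2$. Distinguishing $h(z)\geq3\eps$ from $h(z)<3\eps$, we also obtain
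\begin{equation}\label{mobility}
|a(h,x)-h(z)^m|\lesssim h(z)^m\min\{1,\eps/h(z)\}.
\end{equation}

Fix $x$ and consider the direction $\phi_x=\rho_j'(\cdot-x)$. For $U\in\cC$ we have
\[
\partial_{\phi_x}U=-P_j\nabla U(x),\qquad(h,\phi_x'')=-\partial_x^3P_jh(x),\qquad\partial_{\phi_x}P_jh(x)=(\rho_j',\rho_j)=0 .
\]
By the last identity, $a(h,x)$ is constant on lines in direction $\phi_x$.

We integrate by parts on these lines against $\Phi=\Theta\,a(h,x)\nabla F(x)$. At an endpoint of the intersection of a line with $E_+$, the profile $h$ has a zero in the support of $\phi_x$, and so $\Phi=0$ there. Hence there is no boundary term, and \eqref{line} gives
\[
\int\Phi\,P_j\nabla U(x)\,d\nu=\int U\big(\partial_{\phi_x}\Phi-\Phi\,\partial_x^3P_jh(x)\big)\,d\nu .
\]
Here
\[
\partial_{\phi_x}\Phi=a(h,x)\Big(\partial_{\phi_x}\Theta\,\nabla F(x)-\Theta\sum_{i,l}\partial_i\partial_lf\,\varphi_i'(x)P_j\varphi_l'(x)\Big).
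\]
Integrating over $x$ yields
\begin{equation}\label{ibp}
\int(\Psi,\nabla U)\,d\nu=\int U\,(R-L_jF)\,d\nu ,
\end{equation}
where $\Psi=\Theta P_j(a\nabla F)$ and
\begin{align*}
R&=(1-\Theta)(J_j,\nabla F)+\int_\T a\,\partial_{\phi_x}\Theta\,\nabla F\,dx\\
&\quad+\sum_{i,l}\partial_i\partial_lf\int_\T\varphi_i'\big(h^m\varphi_l'-\Theta a\,P_j\varphi_l'\big)dx .
\end{align*}

The first two terms of $R$ are bounded by $C2^{3j}(1+\|h\|_\infty)^{m+1}1_{\mathcal B}$. For the third we use \eqref{mobility}. Altogether $\|R\|_{L^2(\nu)}\lesssim\eps^{\min\{m,1\}}$. Again by \eqref{mobility},
\[
|\Psi-h^m\nabla F|\lesssim h^m\big(\min\{1,\eps/h\}+2^{-j}+1_{\mathcal B}\big),
\]
so that $\int\!\int_\T h^{-m}(\Psi-h^m\nabla F)^2\,dx\,d\nu\lesssim\eps^{\min\{m,1\}}$. By the Cauchy--Schwarz inequality, the left-hand side of \eqref{ibp} thus differs from $\cE(F,U)$ by at most $C\eps^{\min\{m,1\}/2}\|U\|_1$.
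\end{proof}

\begin{proof}[Proof of Proposition~\ref{unique}]
Since $L^2(\nu)$ is dense in $\H^*$, the estimate \eqref{energy} extends $G\mapsto\int_0^tG(h_s)\,ds$ to a bounded linear map $I_t:\H^*\to L^2(\P)$. In this proof $\|\cdot\|$ is the norm of $L^2(\P)$.

{\bf Step 1.} The drift is more regular than the martingale. Fix $\varphi$, set $G_j=(J_j,\varphi')$ and $G_0=0$, and let $A^j_t=I_t(G_j-G_{j-1})$. We have $\|G_j\|_{L^2(\nu)}\lesssim2^{3j}$. Lemma~\ref{lem:generator} for $F=(h,\varphi)$ and the two bounds in Definition~\ref{def} give, for some $c'>0$,
\begin{equation}\label{young}
\|A^j_t-A^j_s\|\lesssim\min\big\{2^{-cj}|t-s|^{1/2},\,2^{3j}|t-s|\big\}\lesssim2^{-c'j}|t-s|^{1/2+c'} .
\end{equation}
Hence the drift $A=\sum_jA^j$ in \eqref{weak} has vanishing quadratic variation, and $\|(h_t-h_s,\varphi)\|\lesssim|t-s|^{1/2}$.

{\bf Step 2.} For every $F\in\H$, the process $F(h_t)-I_t(LF)$ is a martingale. By continuity in $F$ we may assume that $F$ is given by \eqref{cyl}. We expand $F(h_t)-F(h_0)$ to second order along the dyadic partitions $(t_l)$ of $[0,t]$. By Step~1 we obtain, in probability, the stochastic integral and the second-order term of It\^o's formula, plus the limit of the Riemann sums
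\[
\sum_i\sum_l\partial_if(h_{t_l})\big(A_{t_{l+1}}(\varphi_i)-A_{t_l}(\varphi_i)\big).
\]
Replace $A$ by $A^j$ here. By \eqref{young} and the Cauchy--Schwarz inequality, the sums for the $n$-th and the $(n+1)$-th partition differ in $L^1(\P)$ by at most $C2^{-c'(n+j)}$. We may therefore exchange the limit in $n$ with the sum over $j$. For fixed $j$ the Riemann sums converge to a Lebesgue integral. It follows that $F(h_t)-F(h_0)-\lim_jI_t(L_jF)$ is a square integrable stochastic integral. By Lemma~\ref{lem:generator}, the limit equals $I_t(LF)$.

{\bf Step 3.} Conclusion. Let $X$ be bounded and $\mathcal F_s$-measurable. For $t\geq s$ define $q_t\in L^\infty(\nu)$ by $\E[XG(h_t)]=\int Gq_t\,d\nu$. By Step~2,
\[
\int F(q_t-q_s)\,d\nu=\int_s^t\!\int q_r\,LF\,d\nu\,dr\qquad\text{for }F\in D(L).
\]
Let $\Pi$ be the spectral projection of $L$ for a bounded interval. Then $\Pi q_t$ solves the linear differential equation with the bounded generator $L\Pi$, so $\Pi q_t=T_{t-s}\Pi q_s$. Exhausting the spectrum gives $q_t=T_{t-s}q_s$, which is the claim.
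\end{proof}

\section{Existence of a solution}\label{sec:exist}

We use the following results from \cite[Theorems~7.2.1, 7.2.2, 5.2.2, 5.2.3 and 5.7.1]{FOT11}. Let $K$ be a compact metric space and $\nu$ a probability measure with full support. Let $(\cE,\H)$ be a regular, strongly local Dirichlet form on $L^2(\nu)$ with $1\in\H$ and with a carr\'e du champ $\Gamma$, normalized by $\cE=\int\Gamma\,d\nu$. Then:
\begin{itemize}
\item There is a reversible Markov process with continuous paths in $K$ whose semigroup is that of $\cE$. We denote its stationary law by $\P_\nu$.
\item To each $F\in\H$ is associated, linearly, a continuous martingale $M^F$ with $\langle M^F\rangle_t=2\int_0^t\Gamma(F)(h_s)\,ds$. For $F\in D(L)$,
\begin{equation}\label{dynkin}
F(h_t)-F(h_0)=\int_0^tLF(h_s)\,ds+M_t^F .
\end{equation}
\item For $F\in\H\cap C(K)$ and $t\leq T$, the Lyons--Zheng decomposition
\[
F(h_t)-F(h_0)=\tfrac12M^F_t-\tfrac12\big(\hat M^F_T-\hat M^F_{T-t}\big)
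\]
holds under $\P_\nu$, where $\hat M^F$ is $M^F$ evaluated on the path reversed at time $T$.
\end{itemize}
By the Burkholder--Davis--Gundy inequality, the last item implies for $q\geq2$ that
\begin{equation}\label{lz}
\E_\nu\sup_{t\leq T}|F(h_t)-F(h_0)|^q\leq C_q\,T^{q/2}\int\Gamma(F)^{q/2}\,d\nu .
\end{equation}
These results apply to $\cE_N$ on $K_N$ and define $h^N$.

\begin{proposition}[Existence]\label{exist}
For every probability density $p\in L^\infty(\nu)$ there is a solution with initial law $p\nu$, and it has the regularity stated in Theorem~\ref{thm}.
\end{proposition}

\begin{proof}
It suffices to treat $p=1$, since Definition~\ref{def} is stable under multiplying the probability measure by the bounded density $p(h_0)$.

Let $K$ be the set of non-negative measures of mass $\bar h$ on $\T$, with the weak topology. It is compact and metrizable, and $\nu$ has full support in it. By the Stone--Weierstrass theorem, $\cC$ is dense in $C(K)$. By Lemma~\ref{lem:basic}~i), the form $(\cE,\H)$ is thus regular and strongly local, and we obtain a stationary process $h$ in $K$.

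Apply \eqref{lz} to $F=P_jh(x)$, for which $\Gamma(F)\lesssim2^{3j}\|h\|_\infty^m$. The norm of $h(x)-P_jh(x)$ in $L^q(\nu)$ is $\lesssim2^{-j/2}$. Choosing $2^{-4j}$ comparable to $|t-s|$ gives
\begin{equation}\label{holder}
\E_\nu|h_t(x)-h_s(z)|^q\lesssim|t-s|^{q/8}+|x-z|^{q/2} .
\end{equation}
Kolmogorov's criterion provides a H\"older continuous modification. Both versions are continuous in $K$, so they are indistinguishable.

Since $\int G\,T_rG\,d\nu\geq0$, we have
\[
\E_\nu\Big|\int_0^tG(h_r)\,dr\Big|^2\leq2te^t\int_0^\infty e^{-r}\int G\,T_rG\,d\nu\,dr=2te^t\|G\|_{-1}^2 .
\]
By stationarity this is \eqref{energy}. In particular $I_t$ is defined on $\H^*$ as in Section~\ref{sec:unique}.

All terms in \eqref{dynkin} are then continuous maps from $\H$ to $L^2(\P_\nu)$. Hence $F(h_t)-F(h_0)=I_t(LF)+M^F_t$ for all $F\in\H$. For $F=(h,\varphi)$, Lemma~\ref{lem:generator} identifies $I_t(LF)$ with the limit in \eqref{weak}, and $\langle M^F\rangle_t=2\int_0^t\!\int_\T h_s^m(\varphi')^2\,dx\,ds$. These martingales are the coordinates of a continuous square integrable martingale in $H^{-2}(\T)$. By the martingale representation theorem \cite[Theorem~8.2]{DPZ14}, on an extension of the probability space they are the stochastic integrals in \eqref{weak}.
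\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
After Propositions~\ref{unique} and~\ref{exist}, two assertions remain. The law of $h_t$ is $(T_tp)\nu$, which converges to $\nu$ by Lemma~\ref{lem:basic}~iii).

Now let $m>2$, and choose $\gamma<1/2$ with $\gamma(m+3)>5/2$. Write $\eps=2^{-\gamma j}$ and $J=[x-2^{-j},x+2^{-j}]$. Omitting $\theta$ changes $J_j(h)(x)$ by at most
\[
C\eps^m\,2^{3j}\,(\osc_Jh)\,1(\textstyle\min_Jh\leq2\eps).
\]
By Lemma~\ref{lem:repulsion}, the norm of this in $L^1(\nu)$ is $\lesssim\eps^{m+3}2^{5j/2}$, which tends to $0$. As the law of $h_t$ is bounded by $C\nu$, Definition~\ref{def} without $\theta$ is equivalent to Definition~\ref{def} with this $\gamma$.
\end{proof}

\section{Convergence of lattice models}\label{sec:convergence}

The proof of Theorem~\ref{thm2} rests on two lemmas, whose proofs are deferred to Section~\ref{sec:proofs}. The first says that limits of lattice functions of bounded energy have a weak gradient in $E_+$.

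\begin{lemma}[Lower semicontinuity]\label{lem:liminf}
Let $u_N$ be uniformly bounded functions in the domain of $\cE_N$, with $\sup_N\cE_N(u_N)<\infty$. If $u_N\nu_N\to u\nu$ weakly on $E$ along a subsequence, then $u\in\W$, and $\cE(u)\leq\liminf\cE_N(u_N)$ along this subsequence.
\end{lemma}

This gives no information on $u$ near ruptured profiles, which the process does reach if $m<7$. The second lemma says that no such information is needed.

\begin{lemma}[Density]\label{lem:HW}
$\H=\W$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemma~\ref{lem:static}, $\nu_N\to\nu$ weakly. The lower semicontinuity of the relative entropy shows that the limiting initial law has a density $p$. The entropy bound also makes the $p_N$ uniformly integrable.

{\bf Step 1.} Tightness. Let $e_i$ be the hat function with $e_i(x_l)=\delta_{il}$. For $F\in\cC$,
\[
\nabla_iF=N^2\int_\T e_i(x)\int_x^{x+1/N}\nabla F(z)\,dz\,dx
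\]
is a local average of $\nabla F$, and $\frac1N\sum_i(\nabla_iF)^2\leq\|\nabla F\|_2^2$ by Jensen's inequality. With Lemma~\ref{lem:static} this has two consequences. First,
\begin{equation}\label{limsup}
\cE_N(F)\to\cE(F)\qquad\text{for }F\in\cC .
\end{equation}
Second, the proof of \eqref{holder} applies to the stationary lattice processes, uniformly in $N$. They are thus tight in $C([0,T]\times\T)$. By uniform integrability of the $p_N$, so are the $h^N$.

{\bf Step 2.} Resolvents. Let $R_N$ and $R$ be the resolvents at $1$ of the generators of $\cE_N$ and $\cE$, and let $G\in\cC$. The function $u_N=R_NG$ is bounded by $\sup|G|$ and minimizes
\[
Q_N(v)=\cE_N(v)+\int(v^2-2Gv)\,d\nu_N .
\]
In particular $Q_N(u_N)\leq0$, so $\cE_N(u_N)$ is bounded. Likewise, $RG$ minimizes the corresponding functional $Q$ over $\H$.

Every subsequence has a further subsequence along which $u_N\nu_N\to u\nu$ for some bounded $u$. By Lemmas~\ref{lem:liminf} and~\ref{lem:HW}, $u\in\H$ and $Q(u)\leq\liminf Q_N(u_N)$ along it. Hence $Q(RG)\leq\liminf_NQ_N(u_N)$. For $F\in\cC$, minimality and \eqref{limsup} now give
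\begin{equation}\label{resolvent}
\begin{split}
\limsup_N\|R_NG-F\|_{L^2(\nu_N)}^2&\leq\limsup_N\big(Q_N(F)-Q_N(u_N)\big)\\
&\leq Q(F)-Q(RG)=\|F-RG\|_1^2 .
\end{split}
\end{equation}

{\bf Step 3.} Identification of the limit. Write $U_N\to U$ if for every $\delta>0$ there is $F\in\cC$ with
\[
\|U-F\|_{L^2(\nu)}+\limsup_N\|U_N-F\|_{L^2(\nu_N)}\leq\delta .
\]
This convergence is preserved by linear combinations and by multiplication with elements of $\cC$. By \eqref{resolvent}, and since resolvents are contractions, $U_N\to U$ implies $R_NU_N\to RU$.

The semigroups $T^N_t$ and $T_t$ are obtained from $R_N$ and $R$ by applying the function $r\mapsto e^{t-t/r}$, which is a uniform limit of polynomials on $[0,1]$. Hence $U_N\to U$ also implies $T_t^NU_N\to T_tU$.

Let $F_1,\dots,F_n\in\cC$. By the Markov property, $\E\prod_lF_l(h^N_{t_l})=\int U_Np_N\,d\nu_N$, where $U_N$ is built from the $F_l$ by multiplications and applications of $T^N$. The $U_N$ are uniformly bounded and converge to the corresponding expression $U$ for $T$. Approximate $U$ by uniformly bounded elements of $\cC$, and use the uniform integrability of the $p_N$. This gives $\int U_Np_N\,d\nu_N\to\int Up\,d\nu$, which identifies the limit as $\P_{p\nu}$.
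\end{proof}

\subsection{Proof of Lemma~\ref{lem:liminf} and Lemma~\ref{lem:HW}}\label{sec:proofs}

If $V$ is not quadratic, the logarithmic derivative of $\nu_N$ in a fixed direction is not asymptotically a function of the macroscopic profile. We remedy this by making the direction random, using an approximate Stein kernel \cite{Ste86}.

\begin{proof}[Proof of Lemma~\ref{lem:liminf}]
Let $g_N(h,x)=\nabla_iu_N(h)$ for $x\in[x_i,x_{i+1})$, so that $(g_N,1)=0$. Fix $\psi$ and set $\phi=\psi'$. Call $\Phi:E\to\R$ admissible for $\psi$ if it is Lipschitz, vanishes outside $\{\delta\leq h\leq1/\delta\}$ for some $\delta>0$, and has a continuous derivative $\partial_\phi\Phi$.

{\bf Step 1.} For admissible $\Phi$,
\begin{equation}\label{limitibp}
\int\Phi\,(g_N,\psi)\,d\nu_N\to\int u\big(\partial_\phi\Phi+(h,\phi'')\Phi\big)\,d\nu .
\end{equation}

For $\tau\in C_c^1(\R)$ write $\tau^*=\tau V'-\tau'=-e^V(\tau e^{-V})'$. A function that is orthogonal in $L^2(e^{-V})$ to all $\tau^*$ is constant, so the $\tau^*$ are dense among the centered functions. Moreover $\int\eta\,\tau^*(\eta)e^{-V}d\eta=\int\tau e^{-V}$. Given $\kappa>0$, we can therefore choose $\tau$ with
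\[
\int\tau e^{-V}=1,\qquad\int(\tau^*(\eta)-\eta)^2e^{-V}d\eta\leq\kappa^2 .
\]

We use $(\eta_i)$, which ranges over a subset of the hyperplane $\sum_i\eta_i=0$, as coordinates on $K_N$. Set
\[
a_i=N\big(\phi(x_{i+1})-\phi(x_i)\big),\qquad c=\frac1N\sum_ia_i\tau(\eta_i),\qquad X_i=\frac{a_i\tau(\eta_i)-c}{\sqrt N}.
\]
The vector field $X$ takes values in that hyperplane. Its divergence there is thus $N^{-1/2}(1-\frac1N)\sum_ia_i\tau'(\eta_i)$. In terms of $h$, it is the piecewise affine direction $\phi^N$ of mean zero with
\[
\phi^N(x_{i+1})-\phi^N(x_i)=\frac{a_i\tau(\eta_i)-c}{N}.
\]
Note that $\sum_ia_i=0$. By \eqref{maximal} for the function $\tau-1$, both $c$ and $\|\phi^N-\phi\|_\infty$ tend to $0$ in $L^2(\nu_N)$.

Since $\Phi$ vanishes near the boundary of $K_N$, integration by parts gives
\begin{equation}\label{latticeibp}
-\int\Phi\,\partial_Xu_N\,d\nu_N=\int u_N\big(\partial_X\Phi-S_N\Phi\big)\,d\nu_N,
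\end{equation}
where
\[
S_N=\frac1{\sqrt N}\sum_ia_i\tau^*(\eta_i)-\frac c{\sqrt N}\sum_iV'(\eta_i)+\frac1{N^{3/2}}\sum_ia_i\tau'(\eta_i).
\]
The last term is $O(N^{-1/2})$. The middle term tends to $0$ in $L^1(\nu_N)$, by the Cauchy--Schwarz inequality and \eqref{maximal} for $V'$. Again by \eqref{maximal}, the first term is within $C\kappa$ in $L^2(\nu_N)$ of
\[
\frac1{\sqrt N}\sum_ia_i\eta_i=(h',\phi')=-(h,\phi''),
\]
with $C$ independent of $\tau$. Comparing difference quotients, we see that $|\partial_X\Phi-\partial_\phi\Phi|\leq{\rm Lip}(\Phi)\|\phi^N-\phi\|_\infty$ almost everywhere. So the right-hand side of \eqref{latticeibp} is asymptotically within $C\kappa$ of the right-hand side of \eqref{limitibp}.

Summation by parts gives $-\partial_Xu_N=(g_N,\psi^N)$, where $\psi^N$ is a step function that jumps by $\phi^N(x_i)/N$ at $x_i$. With the right additive constant, $\|\psi^N-\psi\|_\infty\to0$ in $L^2(\nu_N)$. The mobility is bounded below on the support of $\Phi$, so $\int\Phi^2\|g_N\|_2^2\,d\nu_N$ is bounded. Hence the left-hand sides of \eqref{latticeibp} and \eqref{limitibp} differ by $o(1)$. Since $\kappa$ was arbitrary, \eqref{limitibp} follows.

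{\bf Step 2.} Conclusion. Let $\Psi(h,x)=\sum_l\Phi_l(h)\psi_l(x)$ be a finite sum with $\Phi_l$ admissible for $\psi_l$. On compact subsets of $\overline{E_+}$, the lattice mobility converges uniformly to $h^m$. By the Cauchy--Schwarz inequality and $\nu_N\to\nu$,
\[
\Big|\lim\int(g_N,\Psi)\,d\nu_N\Big|^2\leq\liminf\cE_N(u_N)\int\!\!\int_\T h^{-m}\Psi^2\,dx\,d\nu .
\]
By the Riesz theorem, the limit equals $\int(g,\Psi)\,d\nu$ for a function $g$ with
\[
\int\!\!\int_\T h^mg^2\,dx\,d\nu\leq\liminf\cE_N(u_N).
\]
Taking $\psi=1$ shows $(g,1)=0$.

For non-constant $\psi$, use the coordinates $h=y+s\phi$ of Section~\ref{sec:form}. The set $E_+$ is a countable union of products of a ball in $y$ and an interval in $s$, each at positive distance from $\partial E_+$. On such a product we take $\Phi=\Phi_0(y)\chi(s)$, with $\Phi_0$ Lipschitz and $\chi$ smooth. By \eqref{line} and \eqref{limitibp},
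\[
\int(g,\psi)\,\chi\mathsf g\,ds=\int u\,(\chi\mathsf g)'\,ds\qquad\text{for almost every }y .
\]
Letting $\chi$ range over a countable dense set, we obtain $u\in\W$ and $\nabla u=g$.
\end{proof}

The idea behind Lemma~\ref{lem:HW} is to lift the film slightly where it is thin, taking the mass from a place where it is thick. This is a Cameron--Martin shift, and it can only increase the mobility where the latter degenerates.

\begin{proof}[Proof of Lemma~\ref{lem:HW}]
We use repeatedly that a limit in $L^2(\nu)$ of a bounded sequence in $\H$ belongs to $\H$.

{\bf Step 1.} Cut-off to compact sets. For $R\geq1$ let
\begin{gather*}
B_R=\{h\in E\,|\,\|\Delta_jh\|_\infty\leq R2^{-j/4}\text{ for all }j\geq1\},\\
\Theta_R=1-\sup_{j\geq1,\ x\in\mathbb Q}\theta\big(2^{j/4}|\Delta_jh(x)|/R\big).
\end{gather*}
The set $B_R$ is compact by the Arzel\`a--Ascoli theorem. We have $\Theta_R=1$ on $B_R$ and $\Theta_R=0$ outside $B_{2R}$. By Lemma~\ref{lem:basic}~ii), $\Theta_R\in\H$ and
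\[
\cE(\Theta_R)\lesssim\sum_j2^{4j}\int\|h\|_\infty^m\,1\big(\|\Delta_jh\|_\infty\geq R2^{-j/4}\big)\,d\nu .
\]
Since $\|\Delta_jh\|_\infty\lesssim2^{-j/3}\|h\|_{C^{1/3}}$, the sum is finite and tends to $0$ as $R\to\infty$. Hence $\Theta_Ru\to u$ in $\W$ for every bounded $u\in\W$.

{\bf Step 2.} The Gaussian case, cf.~\cite{RZ92}. Let $v$ be a bounded function on $E$ that vanishes outside some $B_R$. Suppose that it has a weak gradient on all of $E$, with $\int\|\nabla v\|_2^2\,d\mu<\infty$. We claim that its restriction to $E_+$ belongs to $\H$.

Let $v_n$ be the conditional expectation of $v$ under $\mu$, given the Fourier modes of frequency at most $n$. The modes are independent. By Fubini's theorem, $v_n$ is a Sobolev function of these finitely many variables, and $\nabla v_n$ is the projection onto these modes of the conditional expectation of $\nabla v$. Smoothing in finite dimensions, we obtain uniformly bounded $F_n\in\cC$ with $F_n\to v$ in $L^2(\mu)$ and $\sup_n\int\|\nabla F_n\|_2^2\,d\mu<\infty$. The mobility is bounded on $B_{2R}\cap E_+$. So $\Theta_RF_n$ is bounded in $\H$, and it converges to $v$.

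{\bf Step 3.} Localization. Let $u\in\W$, extended by zero to $E$. By truncation and Step~1, we may assume that $u$ is bounded and vanishes outside $B_R$.

By the Stone--Weierstrass theorem, for any two disjoint compact subsets of $E$ there is a function in $\cC$ with values in $[0,1]$ that equals $0$ on one and $1$ on the other. So $B_R$ admits partitions of unity in $\cC$ subordinate to any open cover. Every $h\in E$ exceeds $\bar h/2$ on some closed arc, and this is an open condition. We may thus assume that $u$ vanishes outside a compact set $S\subset B_R\cap\overline{E_+}$, all of whose elements satisfy $h\geq\bar h/2$ on a fixed open arc $I$.

{\bf Step 4.} The shift. Choose $\phi$ of mean zero with $\phi=1$ outside $I$, and let $0<s\leq\bar h/(2\|\phi\|_\infty)$. Considering $I$ and its complement separately, we see that
\begin{equation}\label{lift}
h\in E_+,\quad h+s\phi\in S\qquad\implies\qquad h+s\phi\geq\max\{s,h/2\}.
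\end{equation}
Choose $\chi\in\cC$ with $\chi=1$ on $S\cap\{\min h\geq s\}$ and $\chi=0$ on $S\cap\{\min h\leq s/2\}$. Then $\chi u$ vanishes outside a compact subset of $E_+$, and so it satisfies the hypotheses of Step~2. The density in \eqref{cm} is bounded on bounded sets, so the same is true of $(\chi u)(\cdot+s\phi)$.

By \eqref{lift}, this function coincides on $E_+$ with $u_s:=u(\cdot+s\phi)$. Hence $u_s\in\H$. By Lemma~\ref{lem:basic}~i), its gradient is $(1_S\nabla u)(\cdot+s\phi)$. Now \eqref{lift} and \eqref{cm} give, uniformly in $s$,
\[
\cE(u_s)\leq2^m\int\big(1_S\Gamma(u)\big)(h+s\phi)\,d\nu\lesssim\cE(u).
\]
Finally, $u_s\to u$ in $L^2(\nu)$ as $s\to0$, by continuity of translations on each line. Thus $u\in\H$.
\end{proof}

\section{Rupture of the film}\label{sec:rupture}

Fix disjoint closed arcs $A_1,\dots,A_k\subsetneq\T$ of positive length, and let $A_a^\eps$ be the open $\eps$-neighbourhood of $A_a$. Set
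\begin{align*}
Z&=\{h\in\overline{E_+}\,|\,\textstyle\min_{A_a}h=0\text{ for all }a\},\\
Z_\eps&=\{h\in\overline{E_+}\,|\,\textstyle\inf_{A_a^\eps}h<\eps\text{ for all }a\}.
\end{align*}
The upper bounds in Theorem~\ref{thm3} come from test functions, and the lower bounds from measures that approach $Z$. The following two lemmas are proved in Section~\ref{sec:proofs2}.

\begin{lemma}\label{lem:test}
For all small $\eps=2^{-n}$ there is $U_\eps\in\H$ with values in $[0,1]$ such that, almost everywhere, $U_\eps=1$ on $Z_\eps$ and $U_\eps=0$ outside $Z_{64\eps}$. Moreover
\[
\nu(Z_{64\eps})\lesssim\eps^k,\qquad\cE(U_\eps)\lesssim\eps^{k+m-8}.
\]
\end{lemma}

\begin{lemma}\label{lem:flow}
Let $\kappa\in(0,1/4)$, and set $\eps_n=2^{-n(1/2+2\kappa)}$ and $\beta=2-m+6/(1+4\kappa)$. For all large $n$ there are probability densities $p_n$ with respect to $\nu$ that vanish outside $Z_{3\eps_n}$ and satisfy
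\[
p_n\lesssim\eps_n^{-k},\qquad\|p_{n+1}-p_n\|_{-1}^2\lesssim\eps_n^{\beta-k}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm3}]
It suffices to work under $\P_\nu$. The set $\cT_k$ is the union of the sets $\cT=\{t\,|\,h_t\in Z\}$ over all choices of arcs with rational endpoints. So it suffices to prove the assertions for $\cT$.

{\bf Step 1.} A hitting estimate. By \eqref{lz} and density, every $F\in\H$ satisfies
\[
\E_\nu\sup_{t\in[0,T]\cap\mathbb Q}F(h_t)^2\leq C\Big(\int F^2d\nu+T\cE(F)\Big)
\]
with a universal $C$. Paths are continuous in $C(\T)$. A path that visits $Z$ during $[0,T]$ therefore visits $Z_\eps$ at a rational time in $[0,T]$. Hence, if $F=1$ almost everywhere on some $Z_\eps$,
\begin{equation}\label{hit}
\P_\nu\big(\cT\cap[0,T]\neq\emptyset\big)\leq C\Big(\int F^2d\nu+T\cE(F)\Big).
\end{equation}

{\bf Step 2.} The case $k\geq8-m$. Here $\cE(U_\eps)\lesssim1$. By Lemma~\ref{lem:basic}~i), $\nabla U_\eps$ vanishes outside $Z_{64\eps}\setminus Z_\eps$. For $\eps=64^{-l}$ these sets are disjoint. Therefore
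\[
F=\frac1n\sum_{l=n+1}^{2n}U_{64^{-l}}
\]
satisfies $\cE(F)\lesssim1/n$ and $\int F^2d\nu\lesssim64^{-n}$, and it equals $1$ on $Z_{64^{-2n}}$. Letting $n\to\infty$ in \eqref{hit} shows that $\cT$ is empty.

{\bf Step 3.} The upper bound for $k<8-m$. Apply \eqref{hit} with $F=U_\eps$ and $T=\eps^{8-m}$. By stationarity, an interval of length $T$ meets $\cT$ with probability $\lesssim T^{k/(8-m)}$. The expected number of intervals of length $T$ needed to cover $\cT\cap[0,1]$ is thus $\lesssim T^{-1+k/(8-m)}$. This gives $\dim\cT\leq1-k/(8-m)$.

{\bf Step 4.} The lower bound for $k<8-m$. Choose $\kappa$ so small that $\beta>k$, and set $\Lambda_n(t)=\int_0^tp_n(h_s)\,ds$. For $|t-s|\leq1$, Lemma~\ref{lem:flow} and \eqref{energy} give
\begin{align*}
\E_\nu|\Lambda_n(t)-\Lambda_n(s)|^2&\lesssim|t-s|^2\eps_n^{-k},\\
\E_\nu|(\Lambda_{n+1}-\Lambda_n)(t)-(\Lambda_{n+1}-\Lambda_n)(s)|^2&\lesssim|t-s|\,\eps_n^{\beta-k}.
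\end{align*}
So for each $t$, $\Lambda_n(t)$ converges almost surely and in $L^2$ to a limit $\Lambda(t)$ with mean $t$. Choosing $n$ with $\eps_n^\beta$ comparable to $|t-s|$, we obtain
\[
\E_\nu|\Lambda(t)-\Lambda(s)|^2\lesssim|t-s|^{2-k/\beta}.
\]
Thus $\Lambda$ has a continuous non-decreasing version.

On a compact interval disjoint from $\cT$, the path avoids $Z_{3\eps_n}$ for large $n$. So the measure $d\Lambda$ is supported in the closed set $\cT$. For $0<\vartheta<1-k/\beta$,
\[
\E_\nu\int_0^1\!\!\int_0^1\frac{d\Lambda(s)\,d\Lambda(t)}{|t-s|^{\vartheta}}\lesssim\sum_{l\geq0}2^{l\vartheta}\,2^l\,2^{-l(2-k/\beta)}<\infty .
\]
By Frostman's energy criterion and stationarity, $\dim(\cT\cap[i,i+1])\geq\vartheta$ whenever $\Lambda(i+1)>\Lambda(i)$. The process is mixing by Lemma~\ref{lem:basic}~iii). By the ergodic theorem, this therefore happens almost surely for infinitely many integers $i$. It remains to let $\vartheta\uparrow1-k/\beta$ and then $\kappa\downarrow0$, so that $\beta\uparrow8-m$.
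\end{proof}

\subsection{Proof of Lemma~\ref{lem:test} and Lemma~\ref{lem:flow}}\label{sec:proofs2}

The form $\cE$ controls local averages of $h$ but not its point values. So we detect a dip through its averages on all scales below $\eps^2$.

\begin{proof}[Proof of Lemma~\ref{lem:test}]
The bound on $\nu(Z_{64\eps})$ follows from Lemma~\ref{lem:repulsion}. For $i\geq0$ write $j=2n+i$, so that $2^{-j}=\eps^22^{-i}$. Define the cylindrical functions
\begin{align*}
F_{x,0}&=1-\theta\big(P_{2n}h(x)/(20\eps)\big),\\
F_{x,i}&=\big(1-\theta(P_jh(x)/(20\eps))\big)\,\theta\big(2^{i/4}|\Delta_jh(x)|/\eps\big)\qquad\text{for }i\geq1,
\end{align*}
and set
\[
U^a=\sup_{x\in A_a^\eps\cap\mathbb Q,\ i\geq0}F_{x,i},\qquad U_\eps=\prod_{a=1}^kU^a .
\]
If $F_{x,i}\neq0$, then $P_jh(x)<40\eps$, so $h<40\eps$ somewhere within distance $\eps^2$ of $x$. Hence $U^a$ vanishes unless $\inf_{A_a^{2\eps}}h<40\eps$, and $U_\eps=0$ outside $Z_{64\eps}$.

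Next let $h\in Z_\eps\cap C^{1/3}$, and pick a rational $x\in A_a^\eps$ with $h(x)<\eps$. Only finitely many $i\geq1$ satisfy $|\Delta_{2n+i}h(x)|\geq2\eps2^{-i/4}$. Let $i$ be the largest one, or $i=0$ if there is none. Then
\[
P_jh(x)\leq h(x)+2\eps\sum_{l\geq1}2^{-l/4}<20\eps ,
\]
and so $F_{x,i}=1$. Thus $U_\eps=1$ almost everywhere on $Z_\eps$.

We turn to the energy. For each $i$ there are at most $2^j$ arcs $J\subset A_a^{2\eps}$ of length $5\cdot2^{-j}$ such that, for every $x\in A_a^\eps$, the arc $[x-2^{1-j},x+2^{1-j}]$ lies in one of them. Write $\omega=\osc_Jh$, so that $|\Delta_jh(x)|\leq\omega$. Since $\|\rho_j'\|_2^2\lesssim2^{3i}\eps^{-6}$,
\[
\Gamma(F_{x,i})\lesssim2^{4i}\eps^{-8}(\eps+\omega)^m\,1\big(\textstyle\min_Jh\leq40\eps\big)\,1\big(i=0\text{ or }\omega\geq\eps2^{-i/4}\big).
\]
The oscillation of a Brownian motion on $J$ has Gaussian tails on the scale $\eps2^{-i/2}$.

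We apply Lemma~\ref{lem:repulsion} to $J$ and to the closures of the $A_b^{2\eps}$ for $b\neq a$. Summing over $J$ and $i$, we obtain
\begin{align*}
\int\sup_{x,i}\Gamma(F_{x,i})\prod_{b\neq a}1(U^b\neq0)\,d\nu
&\lesssim\sum_{i\geq0}2^i\eps^{-2}\cdot2^{4i}\eps^{-8}\cdot\eps^{m+3}e^{-c2^{i/2}}\cdot\eps^{k-1}\\
&\lesssim\eps^{k+m-8}.
\end{align*}
Now replace each supremum in the definition of $U_\eps$ by a finite maximum. By the product rule, the energy of the resulting function is $\lesssim\eps^{k+m-8}$. Passing to the limit as in Lemma~\ref{lem:basic}~ii) gives $U_\eps\in\H$ and the same bound.
\end{proof}

For Lemma~\ref{lem:flow} we start from a typical profile with $k$ zeros. We fill in each zero to height $\eps_n$, with mass taken from its immediate surroundings.

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
{\bf Step 1.} Profiles with prescribed minima. Choose $\phi_1,\dots,\phi_k$ of mean zero with $\phi_a=\delta_{ab}$ on $A_b$. For $y\in E$ and $r\in\R^k$ set
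\[
H(y,r)=y+\sum_a\big(r_a-\textstyle\min_{A_a}y\big)\phi_a .
\]
This is the unique element of $y+{\rm span}\{\phi_a\}$ whose minimum on $A_a$ is $r_a$ for every $a$.

On each such affine subspace, $r$ is a linear coordinate up to a translation. The conditional law of $\mu$ on it has a Gaussian density, which is a fixed positive continuous function of the $(h,\phi_a'')$. This density is bounded below on bounded sets. Hence, for all $G\geq0$ that vanish outside $\{\|h\|_\infty\leq R\}$,
\begin{equation}\label{coarea}
\int\!\!\int_{\R^k}G(H(y,r))\,dr\,d\mu(y)\leq C_R\int G\,d\mu .
\end{equation}

Write $y_*=H(y,0)$. The set of $y$ for which $y_*>0$ outside the interiors of the arcs is open and non-empty, so it has positive measure. On $A_a$ we have $y_*=y-\min_{A_a}y$, and the law of the increments of $y$ there is equivalent to that of Brownian motion.

Almost surely, a Brownian motion $B$ on a compact interval has a unique minimizer $z$, and $B(x)-B(z)\geq c|x-z|^{1/2+\kappa}$ with a random $c>0$. Indeed, the two sides of the minimum are Brownian meanders \cite{Den84}. These are absolutely continuous with respect to the three-dimensional Bessel process \cite{Imh84}, for which this lower bound is classical \cite{DE51}.

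Thus there are a constant $C$ and a set $Y$ with $\mu(Y)>0$ such that for $y\in Y$,
\begin{equation}\label{good}
\|y\|_{C^{1/2-\kappa}}\leq C,\qquad y_*(x)\geq C^{-1}\min_a|x-z_a|^{1/2+\kappa}\quad\text{for all }x\in\T .
\end{equation}
Here $z_a$ is the zero of $y_*$ in $A_a$.

{\bf Step 2.} Filling in the zeros. Fix $b\in C_c^\infty(-3,3)$ with $b=1$ on $[-2,2]$ and $\int b=0$. Let $z_a^n=2^{-n}\lfloor2^nz_a\rfloor$. Sample $y$ from $\mu(\,\cdot\,|\,Y)$ and, independently, $\lambda$ uniformly from $[1,2]^k$. For $t\in[0,1]$ define
\[
h^{(n)}=y_*+\eps_n\sum_a\lambda_a\,b\big(2^n(\cdot-z_a^n)\big),\qquad h^{(n,t)}=(1-t)h^{(n)}+th^{(n+1)},
\]
and let $\zeta=h^{(n,t)}-y_*$.

Let $n$ be large. Within distance $2^{-n-1}$ of $z_a$, the function $\zeta$ equals the constant
\[
r_a:=\lambda_a\big((1-t)\eps_n+t\eps_{n+1}\big).
\]
Outside these neighbourhoods $y_*\gtrsim2^{\kappa n}\eps_n$ by \eqref{good}, whereas $|\zeta|\lesssim\eps_n$. Therefore $h^{(n,t)}\geq\eps_{n+1}$ on $\T$, and its minimum on $A_a$ equals $r_a$ and is attained only at $z_a$. In particular,
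\begin{equation}\label{isH}
h^{(n,t)}=H(y+\zeta,r).
\end{equation}

{\bf Step 3.} The law of $h^{(n,t)}$ is bounded by $C\eps_n^{-k}\nu$. Fix $t$, $\lambda$ and a value $\mathbf z$ of the vector $(z_a^{n+1})_a$, and let $Y_{\mathbf z}\subset Y$ be the corresponding set of $y$. On $Y_{\mathbf z}$ the function $\zeta$ does not depend on $y$. By \eqref{good},
\[
|(y,\zeta'')|\lesssim\eps_n2^n2^{-n(1/2-\kappa)}\leq1,\qquad\|\zeta'\|_2^2\lesssim\eps_n^22^n\leq1 .
\]

Let $R$ be a uniform bound for $\|h^{(n,t)}\|_\infty$. Given $G\geq0$, let $G_{\mathbf z}$ be $G$ times the indicator of the following set: $\|h\|_\infty\leq R$, and the minimizers of $h$ on the arcs $A_a$ are unique and round down to $\mathbf z$. Then $\sum_{\mathbf z}G_{\mathbf z}\leq G$. By Step~2, \eqref{isH} and \eqref{cm},
\[
\int_{Y_{\mathbf z}}G(h^{(n,t)})\,d\mu(y)=\int_{Y_{\mathbf z}}G_{\mathbf z}\big(H(y+\zeta,r)\big)\,d\mu(y)\lesssim\int G_{\mathbf z}\big(H(y,r)\big)\,d\mu(y).
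\]
We sum over $\mathbf z$, integrate over $\lambda$ using $d\lambda\lesssim\eps_n^{-k}dr$, and apply \eqref{coarea}. This bounds the law of $h^{(n,t)}$ by $C\eps_n^{-k}\mu$. As $h^{(n,t)}\in E_+$, the claim follows.

{\bf Step 4.} The cost of the transport. Let $p_n$ be the density of the law of $h^{(n)}$ with respect to $\nu$. By Steps~2 and~3, it vanishes outside $Z_{3\eps_n}$ and is $\lesssim\eps_n^{-k}$.

Since $\int b=0$, we have $h^{(n+1)}-h^{(n)}=\psi'$, where $|\psi|\lesssim\eps_n2^{-n}$ and the support of $\psi$ has length $\lesssim2^{-n}$. Hence
\[
\int_\T(h^{(n,t)})^{-m}\psi^2\,dx\lesssim\eps_n^{2-m}2^{-3n}=\eps_n^\beta .
\]
For $F\in\cC$, we use \eqref{grad}, the Cauchy--Schwarz inequality and Step~3 to conclude that
\begin{align*}
\Big|\int F\,(p_{n+1}-p_n)\,d\nu\Big|^2&=\Big|\int_0^1\E\big(\nabla F(h^{(n,t)}),\psi\big)\,dt\Big|^2\\
&\lesssim\eps_n^\beta\int_0^1\E\,\Gamma(F)(h^{(n,t)})\,dt\lesssim\eps_n^{\beta-k}\cE(F).\qedhere
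\end{align*}
\end{proof}

\appendix

\section{Gibbs measures}

We collect the estimates on $\nu$ and $\nu_N$ that were used above. The first quantifies the entropic repulsion from the substrate.

\begin{lemma}\label{lem:repulsion}
Let $J_1,\dots,J_k$ be disjoint closed arcs such that each of the $k$ complementary arcs has length at least $\delta>0$. Let $\omega_a$ be the oscillation of a standard Brownian motion on an interval of length $|J_a|$. Then for all $\eps>0$ and all measurable $f_a\geq0$,
\[
\int_{\{h\geq0\}}\prod_{a}1\big({\textstyle\min_{J_a}}h\leq\eps\big)\,f_a(\osc_{J_a}h)\,d\mu\leq C\prod_a\E\big[\eps(\eps+\omega_a)^2f_a(\omega_a)\big],
\]
where $C$ depends only on $k$, $\delta$ and $\bar h$. In particular $\mu(\min h=0)=0$.
\end{lemma}

\begin{proof}
Let $G$ be the integrand, including the indicator of $\{h\geq0\}$, viewed as a function on $C(\T)$.

We first remove the constraint on the mass. Let $\mu_s$ be the law of $h+s$ under $\mu$. Choose a smooth $\zeta\geq0$ of integral $1$ that is supported in a complementary arc. For $s\in[0,1]$ we have
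\[
G(h)\leq G(h+s\zeta),\qquad h+s\zeta=(h+s)+s(\zeta-1).
\]
On non-negative functions of mass at most $\bar h+1$, the density in \eqref{cm} for the shift $s(\zeta-1)$ is bounded by $\exp((\bar h+1)\|\zeta''\|_\infty)$. Hence $\int G\,d\mu\leq C\int G\,d\mu_s$. Integrating over $s$ gives $\int G\,d\mu\leq C\int G\,d\bar\mu$, where $\bar\mu=\int_\R\mu_s\,ds$.

The measure $\bar\mu$ describes a Brownian bridge whose starting point is distributed according to Lebesgue measure. Its finite-dimensional distributions are, up to a constant, cyclic products of heat kernels $\mathsf p_t$. So we may run independent Brownian motions on the arcs $J_a$, each started from Lebesgue measure, and weight each complementary arc by the heat kernel killed at zero. For an arc of length $t\geq\delta$ and boundary values $v,w\geq0$, this weight is
\[
\mathsf p_t(v-w)-\mathsf p_t(v+w)\leq Cvw .
\]
Given the increments on $J_a$, the condition $0\leq\min_{J_a}h\leq\eps$ confines the starting point to an interval of length $\eps$. It also bounds both boundary values by $\eps+\omega_a$. This proves the estimate. The last assertion follows by letting $\eps\to0$ with $k=1$.
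\end{proof}

\begin{lemma}\label{lem:static}
Under Assumption~\ref{ass}~i), $\nu_N\to\nu$ weakly on $E$. Uniformly in large $N$, for all $q\geq2$,
\[
\int|h(x)-h(z)|^q\,d\nu_N\lesssim|x-z|^{q/2},\qquad\int\|h\|_\infty^q\,d\nu_N\lesssim1 .
\]
Moreover, for all centered $f\in L^2(e^{-V})$ and all $a_i\in\R$,
\begin{equation}\label{maximal}
\int\max_{l\leq N}\Big|\sum_{i=1}^la_if(\eta_i)\Big|^2d\nu_N\leq C\sum_ia_i^2\int f^2e^{-V},
\end{equation}
where $C$ depends only on $V$ and $\bar h$.
\end{lemma}

\begin{proof}
Let $\mu_N$ be defined like $\nu_N$, but without the constraint $h\geq0$. Under $\mu_N$, the $\eta_i$ are independent variables with density $\varrho=e^{-V}$, conditioned on $\sum_i\eta_i=0$. The density $\varrho$ is bounded, because $\varrho'$ is integrable. So Gnedenko's local limit theorem applies: $\sqrt n\,\varrho^{*n}(\sqrt n\,\cdot)$ converges uniformly to the standard Gaussian density.

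The law of any $n\leq2N/3$ of the $\eta_i$ has the density $\varrho^{*(N-n)}(-\sum\eta_i)/\varrho^{*N}(0)$ with respect to the product measure. By the local limit theorem, this density is uniformly bounded. For $\mu_N$, the first moment bound now follows from the Marcinkiewicz--Zygmund inequality, and the second from Kolmogorov's criterion. The bound \eqref{maximal} follows from Doob's inequality after splitting the indices into two halves.

The moment bounds give tightness, and the local limit theorem gives convergence of the finite-dimensional distributions of $h-h(0)$. Hence $\mu_N\to\mu$. Since $\mu(\min h=0)=0$, we have $\mu_N(E_+)\to\mu(E_+)>0$. All assertions therefore carry over to $\nu_N=\mu_N(\,\cdot\,|\,E_+)$.
\end{proof}

\end{document}
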